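\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\Gb}{\mathbf{G}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GSp}{\mathrm{GSp}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\We}{\mathcal{W}}
\newcommand{\Eu}{\mathfrak{E}}
\newcommand{\Rad}{\mathcal{R}}
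\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Div}{\mathrm{Div}}
\newcommand{\Spd}{\operatorname{Spd}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eu}{\mathrm{eu}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\simi}{\mathrm{sim}}

\title{Horizontal norm compatibility for $\mathrm{GSp}_6$ in the full tower of levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the pushforward of an Eisenstein symbol from a triple product of modular curves to the Siegel sixfold satisfies abstract norm relations, with the degree eight spinor Euler factor, in the whole non-abelian tower of congruence subgroups. Shah proved such relations in the cyclotomic direction at unramified primes. We also remove the unramifiedness hypothesis: with $p$-adic coefficients the relations hold at every prime $\ell\neq p$, for every level and every Schwartz function, and the Euler factor is a Fargues--Scholze excursion operator. One step of the proof applies to an arbitrary pair of reductive groups over an $\ell$-adic field. It gives horizontal norm relations at all levels for every pushforward of the expected cohomological degree, in an abelian tower determined by an equivariant intersection number on a flag variety.
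\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The model for the Euler systems built from Eisenstein classes is that of Kato. His zeta elements live on the modular curves of full level $n$, and the trace from level $n\ell$ to level $n$ either returns the previous element or multiplies it by the Euler factor at $\ell$ \cite[Propositions 2.3 and 2.4]{Kato}. For larger groups one usually asks for less: the level stays hyperspecial at $\ell$ and only the field of definition grows. Relations of this weaker kind were obtained by local zeta integrals in \cite{LSZ} and \cite{GS}, and for a class of spherical varieties by Cai, Fan and Lai \cite{CFL}. Primes dividing the level are normally discarded. For Beilinson--Flach classes, Groutides \cite{Gr2} has bounded the denominators that arise when one uses the correct Euler factors at such primes.

For $\GSp_6$, the relevant class is the pushforward of an Eisenstein symbol placed on one factor of a triple product of modular curves. It is a motivic counterpart of the integral studied in \cite{GG} and \cite{PS}, and its vertical norm relations are due to Cauchi and Rodrigues Jacinto \cite{CRJ}. The underlying pair of groups is not spherical, so the methods above do not apply. Shah \cite{Sh1} nevertheless proved the horizontal relations, by a long explicit study of double cosets within his framework \cite{Sh2}. His theorem concerns hyperspecial primes and the cyclotomic tower. He also suggested that Hecke polynomials should satisfy such relations for a general reason.

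In this article we prove relations for $\GSp_6$ of the same strength as Kato's, starting from an arbitrary level. Along the way we give a general reason of the kind that Shah anticipated.

\subsection{Main result}\label{mainresult}
Let $\Gb=\GSp_6$, $\tilde\Gb=\Gb\times\GG_m$ and $\Hb=\GL_2\times_{\GG_m}\GL_2\times_{\GG_m}\GL_2\subset\Gb$. We embed $\Gb$ in $\tilde\Gb$ as the graph of the similitude $\simi$. Fix a finite set $S$ of primes. At the primes of $S$ we fix a level and a Schwartz function, and we omit them from the notation. Let $\tilde K=\prod_{\ell\notin S}\tilde K_\ell$ be a compact open subgroup of $\tilde\Gb(\mathbb{A}_f^S)$. For $n$ prime to $S$, let $\tilde K(n)\subset\tilde K$ consist of the elements whose component at each $\ell\mid n$ is integral and congruent to $1$ modulo $n$. Let $\OO$ be a commutative ring, and assume one of the following.
\begin{enumerate}
\item[(i)] For all $\ell\notin S$, we have $\tilde K_\ell=\tilde\Gb(\ZZ_\ell)$ and $\ell\in\OO^\times$.
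\item[(ii)] The groups $\tilde K_\ell$ are arbitrary, $S$ contains a prime $p$, and $\OO$ is an algebra over the ring of integers of a finite extension of $\QQ_p$ that contains $\sqrt\ell$ for the finitely many $\ell\notin S$ with $\tilde K_\ell\ne\tilde\Gb(\ZZ_\ell)$.
\end{enumerate}
Let $\phi=\bigotimes\phi_\ell$ be an $\OO$-valued Schwartz function on $(\mathbb{A}_f^S)^2$ that is invariant under $\Hb(\mathbb{A}_f^S)\cap\tilde K$, where $\Hb$ acts through its first factor.

For $c\in\ZZ$ we define in \S\ref{heckepoly} a Hecke operator $\mathfrak{H}_{\ell,c}$ of level $\tilde K_\ell$ with coefficients in $\OO$. At hyperspecial level it is the operator $[\mathfrak{H}_{\ell,c}(\mathrm{Frob}_\ell)]_*$ of \cite{Sh1}. In general, let $\pi$ be the restriction to $\Gb(\QQ_\ell)$ of an irreducible smooth $\overline\QQ_p$-representation of $\tilde\Gb(\QQ_\ell)$. On the $\tilde K_\ell$-invariants, the operator acts by
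\begin{equation}\label{eulerfactor}
\det\bigl(1-\ell^{-c}\sigma\ \big|\ (\mathrm{spin}\circ\varphi_\pi)^{\mathcal{I}'}\bigr).
\end{equation}
Here $\varphi_\pi$ is the Fargues--Scholze parameter, $\sigma$ is a fixed lift of arithmetic Frobenius, and $\mathcal{I}'$ is the prime-to-$p$ part of inertia.

\begin{theoremx}[Theorem \ref{global}]\label{A}
Let $\mathcal{M}$ be an $\OO$-module valued cohomological Mackey functor for $\tilde\Gb(\mathbb{A}_f^S)$, let $\iota_*$ be a Mackey pushforward from Schwartz functions to $\mathcal{M}$, and let $c\in\ZZ$. There are classes $y_n\in\mathcal{M}(\tilde K(n))$, for all $n\geq1$ prime to $S$, such that $y_1=\iota_*(\phi)$ and, for every prime $\ell\notin S$,
\[
\pr_{\tilde K(n\ell),\tilde K(n),*}(y_{n\ell})=\begin{cases}\mathfrak{H}_{\ell,c}\cdot y_n&\text{if }\ell\nmid n,\\ y_n&\text{if }\ell\mid n.\end{cases}
\]
\end{theoremx}

Shah's \cite[Theorem A]{Sh1} follows from case (i): take $\phi$ unramified and $n$ squarefree, and trace $y_n$ to the level at which only the $\GG_m$-component is shrunk. Theorem \ref{A} is new already in case (i). The Galois group of a layer is now $\GSp_6(\mathbb{F}_\ell)\times\mathbb{F}_\ell^\times$, where before it was $\mathbb{F}_\ell^\times$.

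\begin{remark}
The factor (\ref{eulerfactor}) uses the semisimple parameter and the subgroup $\mathcal{I}'$, as is natural for an element of the integral Bernstein centre. At a ramified prime it can have larger degree than the Euler factor of the Weil--Deligne representation, and we make no claim about the latter. We also say nothing about $\ell=p$ in case (ii), or about the non-vanishing of $y_1$ in \'etale cohomology.
\end{remark}

\subsection{Our approach}
As in \cite{Sh1}, the global statement follows formally from a local one. Following \cite{CFL} and \cite{Gr1}, we phrase the latter in terms of Schwartz functions on
\[
\tilde X_\ell=\tilde\Gb(\QQ_\ell)\times^{\Hb(\QQ_\ell)}\QQ_\ell^2 .
\]

\begin{theoremx}[Theorem \ref{local}]\label{B}
Let $\Phi$ be any $\tilde K_\ell$-invariant $\OO$-valued Schwartz function on $\tilde X_\ell$. For every $c\in\ZZ$ and every open subgroup $K'\subset\tilde K_\ell$, the function $\mathfrak{H}_{\ell,c}\Phi$ is the trace of a $K'$-invariant Schwartz function.
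\end{theoremx}

In the language of \cite[Theorem B]{Sh1}, the convolution $\mathfrak{h}_{g,*}(\phi_\ell)$ is a trace from \emph{every} open subgroup of $H_{\ell,g}$. For example, in the unramified case that theorem says that $\ell-1$ divides $\mathfrak{h}_{1,*}(\phi_\ell)(0)$. Ours says that $(\ell-1)(\ell^2-1)^3$ does. So a computation modulo $\ell-1$ cannot suffice.

The first ingredient of the proof is geometric and uses nothing about $\GSp_6$. Let $\Hb\subset\Gb$ now be any connected reductive groups over a finite extension $F$ of $\QQ_\ell$, with Lie algebras $\mathfrak{h}\subset\mathfrak{g}$. Let $\mu$ be a cocharacter of $\Hb_{\bar F}$ that is minuscule for $\Gb$, and let $V$ be a representation of $\Hb$ on which $\mu$ has weights in $\{0,1\}$. Fix a maximal torus of $\Hb_{\bar F}$ through which $\mu$ factors. For a representation $Q$ of $\Hb$, let $e_\mu(Q)$ be the product of the weights $\chi$ of $Q$ with $\langle\chi,\mu\rangle=1$, taken with multiplicity in the symmetric algebra of the character group. Put
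\begin{equation}\label{nu}
\nu=\sum_{\mu'}\frac{e_{\mu'}(\mathfrak{g}/\mathfrak{h})\,e_{\mu'}(V)}{e_{\mu'}(\mathfrak{h})},
\end{equation}
where $\mu'$ runs over the orbit of $\mu$ under the Weyl group of $\Hb$.

\begin{theoremx}[Theorem \ref{abelian}]\label{C}
Suppose that the terms of (\ref{nu}) have degree one. Then $\nu$ is a character of $\Hb_{\bar F}$. Let $K'\subset K$ be compact open subgroups of $\Gb(F)$ such that $gKg^{-1}\cap\ker\nu\subset gK'g^{-1}$ for all $g\in\Gb(F)$. Then for $p\neq\ell$, every Euler operator of $(\Gb,\mu)$ (Definition \ref{eulerop}) maps the $K$-invariant $\overline\ZZ_p$-valued Schwartz functions on $\Gb(F)\times^{\Hb(F)}V$ to traces of $K'$-invariant ones.
\end{theoremx}

The degree hypothesis is the usual requirement that the pushforward have cohomological degree $d+1$ on a Shimura variety of dimension $d$. There is no assumption of sphericity, multiplicity one or unramifiedness. The character $\nu$ is the similitude in our main example, and it is the anticyclotomic character in the standard unitary examples (Example \ref{examples}).

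\subsection{Outline}
Part 1 states two results, Theorems \ref{eulerclass} and \ref{divisibility}, and deduces Theorems \ref{A}--\ref{C} from them. Part 2 proves them.

In \S\ref{cycles} we view the Hecke stack of $\Hb$ on the Fargues--Fontaine curve as a special cycle. Its class is invariant under the Weil group, so an Eichler--Shimura relation shows that the Euler factor annihilates it. Restricting the class to the cycle then shows that the values of $\mathfrak{H}\Phi$ annihilate an equivariant Euler class. Cycles of this kind act on period sheaves over function fields in \cite{LW} and \cite{Wang}, which build on \cite{BZSV}. The Eichler--Shimura relation is a variant of those of V.~Lafforgue \cite{Laf} and Koshikawa \cite{Kos}.

This proves Theorem \ref{C}. However, an Euler class does not detect the full order of a non-cyclic stabilizer, and Theorem \ref{B} needs that order. In \S\ref{unfolding} we recover it at nonzero vectors by partial Fourier transforms, which are a local and integral version of the unfolding in \cite{GG} and \cite{PS}. In \S\ref{convolutions} we treat $\GSp_{2n}$ for $n=0,1,2,3$ in turn. The Euler class handles the zero vector for one value of $c$, and integration along the fibres extends this to all $c$.

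\part{Statements of results}

\section{General notation}

Outside \S\ref{globalsec}, $F$ is a finite extension of $\QQ_\ell$ with residue field of size $q$, and $p\neq\ell$ is a prime. We put $R=\overline\ZZ_p$ and fix $q^{1/2}\in R$. The Weil group is $\We_F$, its cyclotomic character is $\epsilon$, and class field theory is normalized so that $\epsilon$ corresponds to $|\cdot|$. For an algebraic group $\Gb$ we write $G=\Gb(F)$. A compact subgroup of $G$ has an open pro-$\ell$ subgroup, so its Sylow pro-$p$ subgroups are finite.

For a locally profinite space $Z$, we let $\Sc(Z,\OO)$ be the module of locally constant compactly supported functions $Z\to\OO$, and $\Sc(Z)=\Sc(Z,R)$. Groups act on the left, $(g\psi)(x)=\psi(g^{-1}x)$, and $K_x$ is the stabilizer of $x$ in $K$. Haar measures are normalized so that open pro-$\ell$ subgroups have volume in $\ell^\ZZ$. These measures and their quotients take values in $\ZZ[\ell^{-1}]$. The next criterion is a form of \cite[Theorem 3.5.3]{Sh2}.

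\begin{lemma}\label{trace}
Let a profinite group $K$ act continuously on $Z$, let $K'\subset K$ be open, and let $\psi\in\Sc(Z,\OO)^K$. If $\psi(x)\in[K_x:K'_x]\,\OO$ for all $x$, then $\psi$ is the trace of an element of $\Sc(Z,\OO)^{K'}$.
\end{lemma}

\begin{proof}
Dividing $Z$ by an open normal subgroup of $K$ contained in $K'$, we may assume that $K$ is finite. Each $x$ has a $K_x$-stable compact open neighbourhood $U$ on which $\psi$ is constant and which is disjoint from $kU$ for $k\notin K_x$. The trace of $\ch(K'U)$ is $[K_x:K'_x]\,\ch(KU)$. This remains true if a $K$-stable compact open set is removed from $U$. Cover the support of $\psi$ by finitely many sets $KU$, make them disjoint by such removals, and sum.
\end{proof}

\begin{corollary}\label{integral}
Let a finite group $A$ act linearly on a finite-dimensional $F$-vector space $Z$. If $\psi\in\Sc(Z)^A$ and $\psi(x)\in\#A_x\cdot R$ for all $x$, then $\int_Z\psi\in\#A\cdot R$.
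\end{corollary}

\begin{proof}
We have $\psi=\sum_{a\in A}a\psi'$ for some $\psi'\in\Sc(Z)$, and $A$ preserves the measure.
\end{proof}

\section{Spinor Hecke polynomial at arbitrary level}

\subsection{The Bernstein centre}\label{centre}
Let $\Gb$ be connected reductive over $F$, and let $\mathfrak{Z}(G)$ be the centre of the category of smooth $R[G]$-modules. It embeds in the Bernstein centre over $\overline\QQ_p$. We use two standard facts about the latter \cite{Ber}, \cite[\S2]{BDK}.
\begin{enumerate}
\item[(B1)] An element is determined by the scalars by which it acts on irreducible representations.
\item[(B2)] Let $P=MU$ be parabolic. For each $z$ there is an element $z_M$ of the centre for $M$ that acts on an irreducible $\tau$ by the scalar by which $z$ acts on the unnormalized induction $\mathrm{Ind}_P^G\tau$. For every smooth $\pi$, the endomorphism of the Jacquet module $\pi_U$ induced by $z$ is $z_M$.
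\end{enumerate}

Let $E/F$ be finite, with residue field of size $q_E$. Put $\Gamma=\widehat\Gb\rtimes\mathrm{Gal}(E'/E)$, where $E'/E$ is a finite Galois extension splitting $\Gb$. We need the following results of Fargues and Scholze \cite[Theorem I.9.6, Theorem VIII.4.1, \S IX.4]{FS}.
\begin{enumerate}
\item[(F1)] Every irreducible smooth $\overline\QQ_p$-representation $\pi$ of $G$ has a continuous semisimple parameter $\varphi_\pi$. This is compatible with class field theory for tori, products of groups, twists by characters, central characters and normalized parabolic induction.
\item[(F2)] Let $f$ be a conjugation-invariant regular function on $\Gamma^k$ over $R$, and let $\sigma_1,\dots,\sigma_k\in\We_E$. There is an element of $\mathfrak{Z}(G)$, the \emph{excursion operator} of $f$, that acts on each irreducible $\pi$ by $f(\varphi_\pi(\sigma_1),\dots,\varphi_\pi(\sigma_k))$. It is defined over $\ZZ_p[q^{1/2}]$ if $f$ is.
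\end{enumerate}

\subsection{Euler operators}
Let $\mu$ be a minuscule cocharacter of $\Gb_{\bar F}$ whose conjugacy class is defined over $E$, and let $d$ be the dimension of its flag variety. Let $r$ be the usual representation of $\Gamma$ over $\ZZ_p$ whose weights are the Weyl conjugates of $\mu$.

\begin{definition}\label{eulerop}
For $\alpha=\sum a_i\sigma_i\in R[\We_E]$, let $\mathfrak{D}_\alpha\in\mathfrak{Z}(G)$ be the excursion operator of $\det(\sum a_ir(g_i))$. It acts on $\pi$ by $\det(\alpha\mid r\circ\varphi_\pi)$. For $s\in\frac12\ZZ$ put
\[
\Eu_s=\Bigl\{\mathfrak{D}_\alpha\ \Big|\ \epsilon^s(\alpha):=\sum a_i\epsilon^s(\sigma_i)=0\Bigr\}.
\]
An \emph{Euler operator} is an element of $\Eu_s$ for some $s\in\frac d2+\ZZ$.
\end{definition}

The basic example is $\alpha=1-q_E^{-s}\sigma$, with $\sigma$ a lift of arithmetic Frobenius.

\begin{lemma}\label{formal}
\begin{enumerate}
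\item[(a)] Replacing $r$ by its dual turns $\Eu_s$ into $\Eu_{-s}$.
\item[(b)] If $s-s'\in\ZZ$, each element of $\Eu_s$ is congruent modulo $(q_E-1)\mathfrak{Z}(G)$ to an element of $\Eu_{s'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), replace each $\sigma_i$ by $\sigma_i^{-1}$. For (b), note that $\epsilon^{s'}(\alpha)\equiv\epsilon^s(\alpha)=0$ modulo $q_E-1$, and replace $\alpha$ by $\alpha-\epsilon^{s'}(\alpha)$.
\end{proof}

\subsection{The Hecke polynomial}\label{heckepoly}
Let $G_n=\GSp_{2n}(F)$, with the convention that $G_0=F^\times$ and $\simi=\mathrm{id}$ on $G_0$. Take $E=F$. Let $\mu$ have weights $0$ and $1$ on the standard representation, with $\simi\circ\mu=\mathrm{id}$. Then $r=r_n$ is the spin representation, of dimension $2^n$, and $d=d_n=n(n+1)/2$.

\begin{lemma}\label{twist}
\begin{enumerate}
\item[(a)] For $k\in\frac12\ZZ$ there is a bijection $z\mapsto z^{(k)}$ from $\Eu_s$ to $\Eu_{s-k}$ such that $z$ acts on $\pi\otimes|\simi|^k$ as $z^{(k)}$ acts on $\pi$, for every smooth $\overline\QQ_p$-representation $\pi$ of $G_n$.
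\item[(b)] If $n\geq1$ and the centre of $G_n$ acts trivially on $\pi$, then $\Eu_s$ and $\Eu_{-s}$ give the same set of endomorphisms of $\pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By (B1), applied to $\GSp_{2n}$ in (a) and to $\mathrm{PGSp}_{2n}$ in (b), we can compare operators on irreducible $\pi$. Twisting by $|\simi|^k$ tensors $r\circ\varphi_\pi$ with $\epsilon^k$. So in (a) we replace $\sum a_i\sigma_i$ by $\sum a_i\epsilon^k(\sigma_i)\sigma_i$. For (b), we have $r^\vee\simeq r\otimes\omega^{-1}$, where $\omega$ is the character of the dual group given by the cocharacter of scalar matrices. Hence $r\circ\varphi_\pi$ is self-dual when $\pi$ has trivial central character, and we replace each $\sigma_i$ by $\sigma_i^{-1}$.
\end{proof}

Let $\mathcal{I}'$ be the kernel of the tame character from the inertia group to $\ZZ_p(1)$. It is normal in $\We_F$ and has pro-order prime to $p$. Fix a lift $\sigma$ of arithmetic Frobenius.

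\begin{proposition}\label{factor}
Let $K\subset G_3$ be compact open and let $c\in\ZZ$. There is $z\in\Eu_c$, defined over $\ZZ_p[q^{1/2}]$, that acts by $\det(1-q^{-c}\sigma\mid(r\circ\varphi_\pi)^{\mathcal{I}'})$ on every irreducible $\pi$ with $\pi^K\neq0$.
\end{proposition}

\begin{proof}
Such $\pi$ lie in finitely many Bernstein components. By (F1), the restriction of $\varphi_\pi$ to inertia is constant on each component. It has finite image because $\varphi_\pi$ is semisimple. So all these parameters are trivial on one open subgroup $\mathcal{I}''\subset\mathcal{I}'$. Let $\beta\in\ZZ_p[\We_F]$ be the average of a set of representatives for $\mathcal{I}'/\mathcal{I}''$. It acts on $r\circ\varphi_\pi$ as the projector onto the $\mathcal{I}'$-invariants. Take $z=\mathfrak{D}_\alpha$ with $\alpha=1-q^{-c}\sigma\beta$.
\end{proof}

Embed $G_3$ in $\tilde G=G_3\times F^\times$ as the graph of $\simi$. Then $\tilde G$ is the direct product of this subgroup and the central subgroup $1\times F^\times$, so $\mathfrak{Z}(G_3)$ maps to $\mathfrak{Z}(\tilde G)$. For $\tilde K\subset\tilde G$ compact open, we let $\mathfrak{H}_c$ be the Hecke operator of level $\tilde K$ induced by the element $z$ of Proposition \ref{factor}, for $K=\tilde K\cap G_3$.

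Suppose that $\tilde K=\tilde\Gb(\OO_F)$. By (F1), $\mathfrak{H}_c$ acts by $L(c,\pi^\vee,\mathrm{Spin})^{-1}$ on the spherical vectors of an irreducible representation whose restriction to $G_3$ is $\pi$. It is therefore the covariant action of the polynomial $\mathfrak{H}_{\mathrm{spin},c}(\mathrm{Frob})$ of \cite{Sh1}. In particular, it has coefficients in $\ZZ[\ell^{-1}]$ and does not depend on $p$.

\section{Restriction to a reductive subgroup}\label{general}

Let $\Hb\subset\Gb$ be connected reductive groups over $F$. Let $\mu$ be a cocharacter of $\Hb_{\bar F}$, minuscule for $\Gb$, whose $\Hb$-conjugacy class is defined over $E$. Let $V$ be a representation of $\Hb$ over $F$, possibly zero, on which $\mu$ has weights in $\{0,1\}$. Put $X=G\times^HV$.

Let $\Fl_H\subset\Fl_G$ be the flag varieties, over $E$, of the parabolic subgroups whose Lie algebras are the sums of the $\mu$-weight spaces of weight $\leq0$. Thus $d=\dim\Fl_G$. Let $N$ be the normal bundle of $\Fl_H$, and let $b$ be its rank. A point of $\Fl_H$ determines a weight zero subspace $V^0\subset V$. The quotients $V/V^0$ form a vector bundle $\mathcal{V}$, whose rank we call $e$. A vector $v\in V$ gives a section of $\mathcal{V}$, with zero locus $Z_v$. We write $\eu$ for the top Chern class, and we trivialize Tate twists over $\bar F$.

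\begin{theorem}\label{eulerclass}
For one of the two numbers $s_0=\pm(\frac d2-b)$, the following holds. Let $z\in\Eu_{s_0}$ and $v\in V$. Let $A\subset H$ be a finite subgroup fixing $v$, and let $\Phi\in\Sc(X)^A$. Then for all $m\geq1$,
\[
(z\Phi)(1,v)\cdot\eu(N)=0\quad\text{in}\quad H^{2b}_A(Z_{v,\bar F},R/p^m).
\]
\end{theorem}

\begin{proof}
See \S\ref{cycles}. The sign depends only on conventions for Hecke functors and class field theory, and it will play no role.
\end{proof}

The terms of (\ref{nu}) have degree $b+e-\dim\Fl_H=2b+e-d$.

\begin{theorem}\label{abelian}
Suppose that $2b+e=d+1$. Then $\nu$ is a character of $\Hb_E$. Let $z$ be an Euler operator.
\begin{enumerate}
\item[(a)] If $A\subset H$ is a finite $p$-group fixing $v$ and $\Phi\in\Sc(X)^A$, then $(z\Phi)(1,v)\in\#\nu(A)\cdot R$.
\item[(b)] Let $K'\subset K$ be compact open subgroups of $G$ with $gKg^{-1}\cap\ker\nu\subset gK'g^{-1}$ for all $g\in G$. Then $z\cdot\Sc(X)^K$ is contained in the image of the trace map $\Sc(X)^{K'}\to\Sc(X)^K$.
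\end{enumerate}
\end{theorem}

\begin{proof}
The equivariant pushforward of $\eu(N)\eu(\mathcal{V})$ from $\Fl_H$ to a point has degree one. It is therefore the first Chern class of a character of $\Hb_{\bar F}$. The localization formula \cite{EG} for a maximal torus identifies this character with (\ref{nu}). It is defined over $E$ because all the data are.

(a) Since $\#\nu(A)$ divides $q_E-1$, Lemma \ref{formal}(b) lets us assume that $z\in\Eu_{s_0}$. Put $t=(z\Phi)(1,v)$. The $A$-invariant section $v$ of $\mathcal{V}$ vanishes only on $Z_v$. So $\eu(\mathcal{V})$ lifts to the $A$-equivariant cohomology of $\Fl_{H,\bar F}$ with supports in $Z_v$, which is a module over $H^*_A(Z_{v,\bar F})$. Theorem \ref{eulerclass} gives $t\cdot\eu(N)\eu(\mathcal{V})=0$. Pushing forward, we get $t\cdot c_1(\nu|_A)=0$ in $H^2(A,R/p^m)$. If $p^m\geq\#A$, the Kummer sequence shows that $c_1\colon\mathrm{Hom}(A,\bar F^\times)\to H^2(A,\ZZ/p^m)$ is injective. Thus $c_1(\nu|_A)$ has order $\#\nu(A)$. As $R$ is flat over $\ZZ_p$, we conclude that $t\in\#\nu(A)\cdot R$.

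(b) We check the condition of Lemma \ref{trace} at a point $x$. After translating by an element of $G$, we may assume that $x=(1,v)$. Then $K_x\subset H$ and $K'_x\supset K_x\cap\ker\nu$. So the $p$-part of $[K_x:K'_x]$ divides $\#\nu(A)$, where $A$ is a Sylow $p$-subgroup of $K_x$. Now apply (a).
\end{proof}

To obtain a tower of fields, let $\mathbf{T}$ be the image of $\nu\colon\Hb\to\mathrm{Res}_{E/F}\GG_m$, and apply the theorem to $\Hb\subset\Gb\times\mathbf{T}$. This does not change (\ref{nu}). The hypothesis of (b) holds whenever $K$ and $K'$ are products that differ only in their $\mathbf{T}$-components.

\begin{example}\label{examples}
For $\GL_2\times_{\GG_m}\GL_2\times_{\GG_m}\GL_2\subset\GSp_6$, write the weights of the $i$-th standard representation as $\frac12\simi\pm u_i$. Then $\nu$ is the part of
\[
(\tfrac12\simi+u_1)(u_1+u_2)(u_1+u_3)(u_2+u_3)
\]
that is odd in each $u_i$, divided by $u_1u_2u_3$. Thus $\nu=\simi$. With $V=0$ and $\mu=(1,0,\dots,0)$, one finds
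\[
\nu=\sum_ix_i\ \text{ for }\GL_n\subset\GL_n\times\GL_{n+1},\qquad
\nu=\sum_i\frac{\prod_j(x_i-x'_j)}{\prod_{j\neq i}(x_i-x_j)}=\sum_i(x_i-x_i')\ \text{ for }\GL_n\times\GL_n\subset\GL_{2n},
\]
where $x_i,x'_i$ are the diagonal characters. These computations take place over $\bar F$. They therefore cover the twisted subgroups of \cite{PS}, and the unitary forms of the last two pairs at split, inert and ramified primes. For the diagonal $\GL_2\subset\GL_2^3$ with $V=0$, the character $\nu$ is trivial and the theorem is empty.
\end{example}

\section{Restriction to \texorpdfstring{$\GL_2\times\GL_2\times\GL_2$}{GL2 x GL2 x GL2}}

Let $W$ be a symplectic space of dimension $2n$, so that $G_n=\GSp(W)$. Let $Y_n=Y(W)$ be the space of ordered orthogonal decompositions $y=(W_1,\dots,W_n)$ of $W$ into planes. Then $Y_n=G_n/H_n$, where $H_n$ is the fibre product of $n$ copies of $\GL_2(F)$ over the determinant. We let $H_0=G_0$, so that $Y_0$ is a point.

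\begin{theorem}\label{divisibility}
Let $1\leq n\leq3$ and $(y,v)\in Y_n\times W$. If $n=3$, assume that $v$ lies in the first plane of $y$. Let $A\subset G_n$ be a finite $p$-group fixing $(y,v)$. Then for every Euler operator $z$ and every $\Phi\in\Sc(Y_n\times W)^A$,
\[
(z\Phi)(y,v)\in\#A\cdot R.
\]
\end{theorem}

\begin{proof}
See \S\ref{convolutions}.
\end{proof}

\begin{remark}
The space $Y_2\times W$ is the one attached to the Euler system of \cite{LSZ}. The arguments of the next section therefore also give relations in the full tower for $\GSp_4$, with the Euler factor evaluated at any point of $\frac12+\ZZ$.
\end{remark}

\section{Horizontal norm relations}\label{HNR}

Let $\tilde X=\tilde G\times^{H_3}F^2$, and let $\tilde K\subset\tilde G$ be compact open. Let $\OO_0$ be the ring of integers of $\QQ_p(q^{1/2})$. If $\tilde K=\tilde\Gb(\OO_F)$, we also allow $\OO_0=\ZZ[\ell^{-1}]$.

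\begin{theorem}\label{local}
Let $\OO$ be an $\OO_0$-algebra, $c\in\ZZ$ and $\Phi\in\Sc(\tilde X,\OO)^{\tilde K}$. There is $\Psi\in\Sc(\tilde X,\OO)$ such that
\[
\mathfrak{H}_c\Phi=\int_{\tilde K}k\Psi\,dk.
\]
In particular, $\mathfrak{H}_c\Phi$ is the trace of $\int_{K'}k\Psi\,dk$ for every open subgroup $K'\subset\tilde K$.
\end{theorem}

\begin{proof}
By linearity we may assume that $\Phi$ is a characteristic function and that $\OO=\OO_0$. Identify $X=G_3\times^{H_3}F^2$ with the closed subset of $Y_3\times W$ on which $v\in W_1$. Then $\tilde X=X\times F^\times$, where $G_3$ acts on the first factor and $1\times F^\times$ translates the second. So the stabilizer $\tilde K_x$ of a point $x\in\tilde X$ lies in $G_3$. Let $A$ be a Sylow $p$-subgroup of it.

Restrict $\Phi$ to the copy of $X$ through $x$. Choose an $A$-stable lattice $\Omega\subset W$, and let $v_1$ be the component of $v$ in $W_1$. Then $\Phi(y,v_1)\,\ch(\Omega)(v-v_1)$ extends this restriction to an $A$-invariant Schwartz function on $Y_3\times W$. Restriction to $X$ commutes with $\mathfrak{Z}(G_3)$, so Theorem \ref{divisibility} gives $(\mathfrak{H}_c\Phi)(x)\in\#A\cdot R$. When $\OO_0=\ZZ[\ell^{-1}]$, this holds for every $p\neq\ell$. In both cases we conclude that
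\begin{equation}\label{index}
(\mathfrak{H}_c\Phi)(x)\ \text{is divisible in $\OO_0$ by the index of every open subgroup of }\tilde K_x.
\end{equation}
Let $K_0\subset\tilde K$ be an open pro-$\ell$ subgroup. By Lemma \ref{trace}, $\mathfrak{H}_c\Phi$ is the trace of a $K_0$-invariant function $\Psi_0$. Take $\Psi=\mathrm{vol}(K_0)^{-1}\Psi_0$.
\end{proof}

\begin{remark}\label{dictionary}
Let $\phi\in\Sc(F^2,\OO)$ be invariant under $H_3\cap\tilde K$. Let $\Phi_\phi$ be the $\tilde K$-invariant function that is supported on $\tilde K\cdot(\{1\}\times F^2)$ and satisfies $\Phi_\phi(1,v)=\phi(v)$. The convolution $\mathfrak{h}_{g,*}(\phi)$ of \cite{Sh1} is the function $v\mapsto(\mathfrak{H}_c\Phi_\phi)(g^{-1},v)$. The stabilizer of $(g^{-1},v)$ in $\tilde K$ is conjugate to that of $v$ in $H_3\cap g\tilde Kg^{-1}$. By (\ref{index}) and Lemma \ref{trace}, $\mathfrak{h}_{g,*}(\phi)$ is a trace from every open subgroup of $H_3\cap g\tilde Kg^{-1}$.
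\end{remark}

\subsection{Global relations}\label{globalsec}
We return to the notation of \S\ref{mainresult}. Write $\tilde G$ and $H$ for the groups of $\mathbb{A}_f^S$-points, and put $V=(\mathbb{A}_f^S)^2$. We recall what we need of the formalism of \cite[\S2]{Sh2}. A Mackey functor assigns modules $\mathcal{M}(K')$ to compact open subgroups, together with pullbacks $\pr^*$, traces $\pr_*$ and conjugation maps $g\colon\mathcal{M}(K')\to\mathcal{M}(gK'g^{-1})$. Hecke operators act through these maps. Only subgroups of conjugates of $\tilde K$ will occur, so one may restrict to neat levels if $\tilde K$ is neat. A Mackey pushforward is a family of maps $\iota_{K',*}\colon\Sc(V,\OO)^{H\cap K'}\to\mathcal{M}(K')$ that commutes with traces and with conjugation by $H$, and satisfies
\begin{equation}\label{mackey}
\pr^*\iota_{K',*}(\phi')=\sum_{\gamma\in K''\backslash K'/(H\cap K')}\gamma\cdot\iota_{\gamma^{-1}K''\gamma,*}(\phi')\qquad(K''\subset K').
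\end{equation}

\begin{theorem}\label{global}
Assume (i) or (ii) of \S\ref{mainresult}. There are classes $y_n\in\mathcal{M}(\tilde K(n))$, for $n$ prime to $S$, with $y_1=\iota_{\tilde K,*}(\phi)$, such that $\pr_*(y_{n\ell})$ equals $\mathfrak{H}_{\ell,c}y_n$ if $\ell\nmid n$ and equals $y_n$ if $\ell\mid n$.
\end{theorem}

\begin{proof}
Let $\Sc$ be the compact induction of $\Sc(V,\OO)$ from $H$ to $\tilde G$. For $\Phi\in\Sc^{K'}$, put
\[
\Theta_{K'}(\Phi)=\sum_{g\in K'\backslash\tilde G/H}g\cdot\iota_{g^{-1}K'g,*}\bigl(\Phi(g,-)\bigr)\in\mathcal{M}(K').
\]
The sum is finite, does not depend on the representatives, and commutes with conjugation. To check that it commutes with traces and pullbacks, we may therefore assume that $\Phi$ is supported on the double coset of $1$. Then the trace of $\Phi$ to a larger level is again supported on the double coset of $1$, and its fibre at $1$ is the trace of $\Phi(1,-)$. This gives the compatibility with traces. The compatibility with pullbacks is (\ref{mackey}). Hence $\Theta$ commutes with Hecke operators.

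For $\ell\notin S$, let $\Phi_\ell=\Phi_{\phi_\ell}$ be as in Remark \ref{dictionary}, and let $\Psi_\ell$ be given by Theorem \ref{local}. Define
\[
y_n=\Theta_{\tilde K(n)}\Bigl(\bigotimes_{\ell\mid n}\int_{\tilde K(n)_\ell}k\Psi_\ell\,dk\ \otimes\ \bigotimes_{\ell\nmid n}\Phi_\ell\Bigr).
\]
The arguments of $\Theta$ satisfy the stated relations by Theorem \ref{local}. So do the classes $y_n$.
\end{proof}

\part{Proofs}

\section{Cycles on the Hecke stack}\label{cycles}

In this section we use the notation of \S\ref{general} and put $\Lambda=R/p^m$. All functors are derived. Let $C$ be the completion of $\bar F$.

\subsection{Hecke functors}
Let $\Bun_G$ be the stack of $\Gb$-bundles on the Fargues--Fontaine curve of $F$. We recall three facts.
\begin{enumerate}
\item[(H1)] The semistable locus is open, and each isomorphism class is open and closed in it. The locus of trivial bundles is $[*/G]$. The categories $D_{\text{\'et}}(-,\Lambda)$ of $[*/G]$ and of $[*/G]\times\Spd C$ are both the derived category of smooth $\Lambda[G]$-modules \cite[III.2.4, III.4.5, V.1.1, V.2.3]{FS}.
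\item[(H2)] For a finite set $I$ and a representation $\rho$ of $\Gamma^I$ on a finite free $\ZZ_p$-module, there is an endofunctor $T_\rho$ of $D_{\text{\'et}}(\Bun_G,\Lambda)$ with an action of $\We_E^I$. The assignment $\rho\mapsto T_\rho$ is linear and monoidal, and it is compatible with maps of finite sets \cite[\S IX.2]{FS}. In particular, the underlying functor depends only on the restriction of $\rho$ to the diagonal, and it is functorial in that restriction.
\item[(H3)] Let $u\colon1\to\rho$ and $w\colon\rho\to1$ be equivariant for the diagonal, and let $\gamma\in\We_E^I$. Then $T_w\circ\gamma\circ T_u$ is an endomorphism of the identity functor. Its action on objects extended by zero from $[*/G]$ is, by definition, that of the excursion operator of the function $g\mapsto wgu$ \cite[\S\S VIII.4, IX.4]{FS}. By naturality, it acts on the restriction to $[*/G]$ of any object through the same operator.
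\end{enumerate}
In \cite{FS} these are stated for $E=F$. The general case follows because $T$ is linear over the representations of the Galois factor: via induction, a representation of $\Gamma^I$ is a module over the algebra of functions on $(\We_F/\We_E)^I$, and one takes the summand at the identity coset. See also \cite[\S IX.3]{FS} and \cite[\S3]{Kos}.

The next lemma is Cramer's rule for Hecke functors. For polynomials in a single element of $\We_E$, it follows from the Cayley--Hamilton relation of \cite{Kos}. We use the method of \cite{Laf} and \cite{LZ}.

\begin{lemma}\label{cramer}
Let $\alpha\in R[\We_E]$ and $\mathcal{P}\in D_{\text{\rm\'et}}(\Bun_G,\Lambda)$. There is an endomorphism $\alpha'$ of $T_r\mathcal{P}$ such that $\alpha'\circ\alpha$ is the excursion operator $\mathfrak{D}_\alpha$ of the object $T_r\mathcal{P}$.
\end{lemma}

\begin{proof}
Write $\alpha=\sum_{i=1}^ka_i\sigma_i$, and put $I=\{0,\dots,k\}$ and $\gamma=(1,\sigma_1,\dots,\sigma_k)$. Consider triples $(\rho,u,w)$, where $\rho$ is a representation of $\Gamma^I$ and $u\colon r\to\rho$, $w\colon\rho\to r$ are equivariant for the diagonal. A triple gives an endomorphism $\Sigma=T_w\gamma T_u$ of $T_r$. It also gives a conjugation-equivariant regular map
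\[
f\colon\Gamma^k\to\mathrm{End}(r),\qquad f(g_1,\dots,g_k)=w\,\rho(1,g_1,\dots,g_k)\,u.
\]
By Frobenius reciprocity, $w$ factors through a $\Gamma^I$-map $\rho\to\mathrm{Ind}_\Gamma^{\Gamma^I}r$. Giving its composite with $u$ is the same as giving $f$. The induced representation is a filtered union of representations on finite free $\ZZ_p$-modules. Hence every equivariant $f$ comes from a triple, and $\Sigma=\Sigma_f$ depends only on $f$.

Direct sums show that $f\mapsto\Sigma_f$ is linear. Given two triples, form $\rho\otimes r^\vee\otimes\rho'$, with $r^\vee$ placed at the index $0$, together with the maps
\[
(u\otimes1\otimes u')(\mathrm{coev}\otimes1)\quad\text{and}\quad(1\otimes\mathrm{ev})(w\otimes1\otimes w').
\]
The function of this triple is $ff'$. Since $T$ is monoidal, its endomorphism is $(1\otimes\mathrm{ev})(\Sigma_f\otimes1\otimes\Sigma_{f'})(\mathrm{coev}\otimes1)$, which equals $\Sigma_f\Sigma_{f'}$. So $f\mapsto\Sigma_f$ is a ring homomorphism, and we extend it $R$-linearly.

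This homomorphism sends $r(g_i)$ to $\sigma_i$. It sends a scalar function to its excursion operator, as one sees by tensoring a datum of (H3) with $r$ placed at the index $0$. Take for $\alpha'$ the image of the adjugate of the matrix $\sum a_ir(g_i)$.
\end{proof}

\subsection{Modifications}\label{modifications}
For an $F$-variety $Q$, let $Q^\natural$ be the v-sheaf that sends a perfectoid space $S$ over $\overline{\mathbb{F}}_q$ to the set of degree one divisors $D$ on the Fargues--Fontaine curve of $S$, equipped with a map $D\to Q$. Locally on $S$, such a divisor is an untilt of $S$, and it has the same \'etale site as $S$. Thus $Q\mapsto Q^\natural$ preserves fibre products, \'etale covers, closed immersions and their complements. So \'etale cohomology classes, with or without supports, pull back from $Q$ to $Q^\natural$. By simplicial descent, the same holds for quotient stacks. We put $\Div=(\mathrm{Spec}\,E)^\natural=[\Spd C/\We_E]$. It is proper and cohomologically smooth over the point \cite[II.1.21]{FS}, and the Tate twist on it corresponds to $\epsilon$.

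Let $\xi$ be a local equation of $D$. We say that a modification $\mathcal{E}'\dashrightarrow\mathcal{E}$ at $D$ has \emph{type $\mu$} if, in suitable local trivializations, the lattice of $\mathcal{E}'$ at $D$ is $\mu(\xi)$ times that of $\mathcal{E}$. Let $\Fl_H^-\subset\Fl_G^-$ be the flag varieties of $\mu^{-1}$. As $\mu$ is minuscule, the modifications of type $\mu$ with given $\mathcal{E}$ are the sections over $D$ of the twist of $\Fl_G$ by $\mathcal{E}$. Those with given $\mathcal{E}'$ are the sections of the twist of $\Fl_G^-$ by $\mathcal{E}'$ \cite[Proposition 19.4.2]{SW}. The same holds compatibly for $\Hb$. The stack of modifications of type $\mu$ gives a correspondence
\[
\Bun_G\xleftarrow{\ h'\ }\mathrm{Hck}\xrightarrow{\ h\ }\Bun_G\times\Div,
\]
where $h'$ records $\mathcal{E}'$ and $h$ records $(\mathcal{E},D)$. Both maps are proper, representable in spatial diamonds and cohomologically smooth.

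The functor $h_*h'^*(\frac d2)[d]$, pulled back to $\Spd C$ with its descent action of $\We_E$, is $T_r$ or $T_{r^\vee}$ according to the conventions in use \cite[\S\S IX.2--IX.3]{FS}. By Lemma \ref{formal}(a), this affects only the sign of $s_0$. So we write it as $T_r$, and we prove Theorem \ref{eulerclass} with $s_0=\frac d2-b$.

\subsection{The special cycle}
Let $\mathcal{B}$ be the small v-stack of pairs $(\mathcal{F}',\theta)$, where $\mathcal{F}'$ is an $\Hb$-bundle and $\theta$ is a global section of the associated vector bundle $V(\mathcal{F}')$. Let $\mathcal{P}\in D_{\text{\'et}}(\Bun_G,\Lambda)$ be the $*$-pushforward of $\Lambda$ along $\mathcal{B}\to\Bun_G$. Put
\[
\mathcal{Y}=\mathcal{B}\times_{\Bun_G,h'}h^{-1}([*/G]\times\Div),\qquad\kappa\colon\mathcal{Y}\to[*/G]\times\Div.
\]
Smooth base change along $h'$ \cite[Proposition 23.16]{Sch} gives
\begin{equation}\label{basechange}
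(T_r\mathcal{P})|_{[*/G]\times\Div}=\kappa_*\Lambda(\tfrac d2)[d].
\end{equation}

Restricting $\mathcal{F}'$ to $D$ and recording the modification gives a map $\mathcal{Y}\to[\Hb\backslash\Fl_G^-]^\natural$. The preimage of $[\Hb\backslash\Fl_H^-]^\natural$ is the closed substack on which the modification is induced by a modification $\mathcal{F}'\dashrightarrow\mathcal{F}$ of $\Hb$-bundles of type $\mu$. On this substack, $\mathcal{F}$ induces the trivial $\Gb$-bundle at every geometric point. Its Newton point is therefore trivial, and it is semistable. By (H1) for $\Hb$, the locus $\mathcal{Z}$ where $\mathcal{F}$ is trivial is open and closed in this substack. Let $i\colon\mathcal{Z}\to\mathcal{Y}$ be the inclusion.

The $\Hb$-equivariant cycle class of $\Fl_H^-\subset\Fl_G^-$, with supports, is defined over $E$. Its pullback gives a morphism
\[
[\mathcal{Z}]\colon i_*\Lambda\to\Lambda(b)[2b]\quad\text{on }\mathcal{Y}.
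\]
The weights of $\mu$ on $V$ are non-negative, so $V(\mathcal{F}')\subset V(\mathcal{F})$. Hence on $\mathcal{Z}$, we may view $\theta$ as a section of $V(\mathcal{F})$. This gives a map $\mathcal{Z}\to[V/H]=[X/G]$ over $[*/G]$, where $V$ and $X$ are viewed as locally profinite spaces. Regard $\Sc=\Sc(X,\Lambda)$ as a sheaf on $[*/G]$, and pull it back to $[*/G]\times\Div$. Evaluation of functions at points of $X$ gives a map $i^*\kappa^*\Sc\to\Lambda$. We obtain
\begin{equation}\label{composite}
\kappa^*\Sc\longrightarrow i_*\Lambda\xrightarrow{[\mathcal{Z}]}\Lambda(b)[2b].
\end{equation}
By adjunction and (\ref{basechange}), this is a morphism $\cl\colon\Sc\to T_r\mathcal{P}(b-\frac d2)[2b-d]$ on $[*/G]\times\Div$.

\begin{lemma}\label{killed}
Let $z\in\Eu_{s_0}$. After base change along $\Spd C\to\Div$, the composite of $z\colon\kappa^*\Sc\to\kappa^*\Sc$ with (\ref{composite}) is zero.
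\end{lemma}

\begin{proof}
Write $z=\mathfrak{D}_\alpha$ with $\epsilon^{s_0}(\alpha)=0$, and let $\cl_C$ be the base change of $\cl$. It is $\We_E$-equivariant, because $\cl$ is defined over $\Div$, and $\We_E$ acts trivially on its source. For the untwisted action on $T_r\mathcal{P}$, this says that $\sigma\circ\cl_C=\epsilon^{s_0}(\sigma)\cl_C$ for all $\sigma\in\We_E$. Hence $\alpha\circ\cl_C=0$. By Lemma \ref{cramer} and (H3), $\cl_C\circ z=z\circ\cl_C=0$. Finally, (\ref{composite}) is $\kappa^*\cl$ followed by the counit of the adjunction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eulerclass}]
Work over $\Spd C$, and fix a generator $\xi$ of the maximal ideal of $B_{\mathrm{dR}}^+(C)$. The diamond $\Fl_{H,C}^\Diamond$ parametrizes the modifications $\mathcal{F}'\dashrightarrow\mathcal{F}$ of type $\mu$ of the trivial bundle $\mathcal{F}$. The image of $V(\mathcal{F}')$ in the fibre of $V(\mathcal{F})$ at $D$ is $V^0$. So over $Z_v$, the constant section $v$ lies in $V(\mathcal{F}')$. As $A$ fixes $v$, we get a map
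\[
[Z_{v,C}^\Diamond/A]\longrightarrow\mathcal{Z}\times_{\Div}\Spd C.
\]
Its composite with the map to $[X/G]$ factors through $[x/A]$, where $x=(1,v)$. The pullback of (\ref{composite}) is therefore
\[
\Sc\xrightarrow{\ \mathrm{ev}_x\ }\Lambda\xrightarrow{\eu(N')}\Lambda(b)[2b],
\]
where $N'$ is the pullback of the normal bundle of $\Fl_H^-\subset\Fl_G^-$. Here we use the self-intersection formula, but only on the algebraic stack $[\Hb\backslash\Fl_H^-]$.

We identify $N'$. Let $\Xi$ and $\Xi'$ be the lattices at $D$ of the bundles attached to $\mathcal{F}$ and $\mathcal{F}'$ by the representation $\mathfrak{g}/\mathfrak{h}$. Locally, in terms of the weights of $\mu$,
\[
\Xi=\Xi_{-1}\oplus\Xi_0\oplus\Xi_1,\qquad\Xi'=\xi^{-1}\Xi_{-1}\oplus\Xi_0\oplus\xi\Xi_1.
\]
The bundle $N'$ is the weight $-1$ quotient of $\Xi'/\xi\Xi'$, which is $\Xi'/(\Xi\cap\Xi')$. Multiplication by $\xi$ identifies it $A$-equivariantly with the weight $-1$ subbundle of $\Xi/\xi\Xi$. Since $\mathfrak{g}/\mathfrak{h}$ is a self-dual representation of $\Hb$, this subbundle is the algebraic bundle $N^\vee$. Hence $\eu(N')=\pm\eu(N)$.

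The function $\Phi$ is a map $\Lambda\to\Sc$ of sheaves on $[*/A]$. Composing with it in Lemma \ref{killed}, we find that $(z\Phi)(x)\cdot\eu(N)=0$ in $H^{2b}([Z_{v,C}^\Diamond/A],\Lambda)$. Since $Z_v$ is proper, this group is $H_A^{2b}(Z_{v,\bar F},\Lambda)$, by \cite[Theorem 3.7.2]{Hub}, \cite[Lemma 15.6]{Sch} and the Hochschild--Serre spectral sequence.
\end{proof}

\section{Unipotent integrals}\label{unfolding}

An isotropic subspace $L\subset W$ is \emph{adapted} to $y=(W_1,\dots,W_n)$ if $L=\bigoplus(L\cap W_i)$. Let $U_L$ be the unipotent radical of the stabilizer of $L$. It consists of the elements of $\mathrm{Sp}(W)$ that act trivially on $L$ and on $L^\perp/L$. Orbits of unipotent groups on affine varieties are closed, so for $\psi\in\Sc(Y_n)$ we may define
\[
\Rad_L\psi(y)=\int_{U_L\cdot y}\psi\ \in R.
\]
The invariant measure is well defined up to a power of $\ell$. We ignore such factors, since they are units of $R$.

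\begin{definition}
Let $A\subset G_n$ be a finite $p$-group fixing a nonzero vector $v\in W$. A function $\psi\in\Sc(Y_n)^A$ is \emph{$(A,v)$-cuspidal} if
\[
\Rad_L\psi(y)\in\#B\cdot R
\]
for every subgroup $B\subset A$, every $y$ fixed by $B$, and every $L$ adapted to $y$ with $v\in L\subset W^B$.
\end{definition}

\begin{proposition}\label{unfold}
Let $1\leq n\leq3$, let $\psi$ be $(A,v)$-cuspidal, and let $y\in Y_n$ be fixed by $A$. If $n=3$, assume that $v\in W_1$. Then $\psi(y)\in\#A\cdot R$.
\end{proposition}

\begin{proof}
We use induction on $n$. Write $v=\sum v_i$ with $v_i\in W_i$. After renumbering the planes, we are in one of two cases.

\smallskip
\noindent\textit{Case 1: all $v_i$ are nonzero.} This includes $n=1$. The Lagrangian $L=\bigoplus Fv_i$ is adapted to $y$ and is fixed pointwise by $A$. The kernel of $\simi$ on $A$ is finite and unipotent, hence trivial. An element $a\in A$ acts on the vector group $U_L\subset\mathrm{Hom}(W/L,L)$ by the scalar $\simi(a)^{-1}$. So $U_Ly$ is a vector space with origin $y$, and $A$ acts freely away from the origin. Let $\Omega$ be a lattice in it. Corollary \ref{integral} applies to $\psi-\psi(y)\ch(\Omega)$ and gives
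\[
\mathrm{vol}(\Omega)\,\psi(y)\equiv\Rad_L\psi(y)\equiv0\pmod{\#A}.
\]

\noindent\textit{Case 2: $n\geq2$ and $v\in W_1$.} Put $W'=W_1^\perp$, so that $v^\perp=Fv\oplus W'$. The group $A$ preserves $W'$. It embeds in $\GSp(W')$, because an element of the kernel has similitude $1$, fixes $v$, and so is unipotent.

Given $\eta\in W'^*$ and $y'=(W'_2,\dots,W'_n)\in Y(W')$, consider the planes $\{w+\eta(w)v:w\in W'_i\}$. Together with the orthogonal complement of their sum, they form a point $(\eta,y')$ of $Y_n$. This identifies $W'^*\times Y(W')$ with the closed subset of $Y_n$ on which the first plane contains $v$. In these coordinates $y=(0,y_0')$ for some $y_0'$. The groups $A$ and $\mathrm{Sp}(W')$ act diagonally. The group $U_{Fv}$ acts through all translations of $\eta$ and fixes $y'$.

Fix a nontrivial continuous character $\chi\colon F\to\mu_{\ell^\infty}\subset R^\times$, and put
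\[
\psi_w(y')=\int_{W'^*}\psi(\eta,y')\,\chi(\eta(w))\,d\eta\qquad(w\in W').
\]
This is an $A$-invariant Schwartz function of $(w,y')$, and $\psi(y)=\int_{W'}\psi_w(y'_0)\,dw$. By Corollary \ref{integral}, it suffices to show that $\psi_w(y_0')\in\#A_w\cdot R$ for all $w$. For $w=0$ this holds because $\psi_0(y_0')=\Rad_{Fv}\psi(y)$. For $w\neq0$, it follows from the induction hypothesis once we know that $\psi_w$ is $(A_w,w)$-cuspidal. Note that $n-1\leq2$, so there is no condition on the position of $w$.

So let $B\subset A_w$ fix $y'$, and let $L'$ be adapted to $y'$ with $w\in L'\subset W'^B$. The space $L=Fv\oplus L'$ is fixed pointwise by $B$ and is adapted to $(\eta,y')$ for every $\eta$. Let $L'^\circ\subset W'^*$ be the annihilator of $L'$. We have
\[
U_L=U_{L'}\ltimes(U_L\cap U_{Fv}).
\]
The second factor acts through all translations by $L'^\circ$. The first acts unipotently on $W'^*$ and trivially on $W'^*/L'^\circ$. Hence the $U_L$-orbit of $(\eta,y')$ is $(\eta+L'^\circ)\times U_{L'}y'$, with the product measure. As $w\in L'$, we get
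\[
\Rad_{L'}\psi_w(y')=\int_{W'^*/L'^\circ}\Rad_L\psi(\eta,y')\,\chi(\eta(w))\,d\eta.
\]
The finite group $B$ acts trivially on $W'^*/L'^\circ$, so every coset contains a $B$-fixed $\eta$. The integrand therefore lies in $\#B\cdot R$, and so does the integral.
\end{proof}

\section{Convolutions}\label{convolutions}

For $0\leq n\leq3$ and $s\in\frac{d_n}2+\ZZ$, consider the following statement.

\smallskip
\noindent$\mathrm{P}(n,s)$: \emph{if $z\in\Eu_s$, if $A\subset G_n$ is a finite $p$-group fixing $y\in Y_n$, and if $\psi\in\Sc(Y_n)^A$, then $(z\psi)(y)\in\#A\cdot R$.}
\smallskip

We write $\mathrm{P}(n)$ if this holds for all $s$. The statement extends to functions $\psi\colon Y_n\to R$ that are fixed by $A$ and by an open subgroup, but are not compactly supported. Indeed, such a function is fixed by a compact open subgroup $K\supset A$. On $K$-invariant vectors, $z$ acts by a fixed finite linear combination of group elements. So multiplying $\psi$ by the characteristic function of a large $K$-stable compact open set does not change $(z\psi)(y)$.

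\subsection{Descent to a Levi subgroup}

\begin{proposition}\label{descent}
Assume $\mathrm{P}(j)$ for all $j<n$. Let $z$ be an Euler operator of $G_n$, let $A\subset G_n$ be a finite $p$-group fixing $v\neq0$, and let $\Phi\in\Sc(Y_n\times W)^A$. Then $(z\Phi)(-,v)$ is $(A,v)$-cuspidal.
\end{proposition}

\begin{proof}
Let $B\subset A$ fix $y$, and let $L$ be adapted to $y$ with $v\in L\subset W^B$. In each plane $W_i$ that meets $L$ nontrivially, choose a $B$-stable line complementary to $L\cap W_i$. Let $L^*$ be the sum of these lines, and let $W''$ be the sum of the other $j=n-\dim L$ planes. The decomposition $W=L\oplus W''\oplus L^*$ defines a Levi factor
\[
M=\GL(L)\times G_j
\]
of the stabilizer $P=MU_L$ of $L$. Here $G_j$ acts on $W''$ in the standard way, trivially on $L$, and by $\simi$ on $L^*$. Its subgroup $H_j$ fixes $(y,v)$ and contains $B$.

For $\Phi'\in\Sc(Y_n\times W)$, define a function on $M$ by
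\[
\Phi'_M(m)=\int_{U_Ly}\Phi'(my',mv)\,dy'.
\]
The map $\Phi'\mapsto\Phi'_M$ is $M$-equivariant for left translation. It is $U_L$-invariant, because $U_L$ fixes $L$ pointwise. By (B2), $(z\Phi)_M=z_M\Phi_M$. The group $H_j$ scales the measure on $U_Ly$ by the absolute value of an algebraic character. So there is $a\in\ZZ$ with
\begin{equation}\label{equivariance}
\Phi_M(mh)=|\simi(h)|^a\,\Phi_M(m)\qquad(h\in H_j).
\end{equation}

We next factor $z_M$. The weights of $r_n$ that act trivially on $L$, when viewed as cocharacters, are exactly the weights of $r_j$. Decomposing under the centre of the dual group of $\GL(L)$, we get $r_n|_{\widehat M}=r_j\oplus r'$ over $\ZZ_p$. If $z=\mathfrak{D}_\alpha$, then by (F1) the element $z_M$ acts on an irreducible $\tau$ by the determinant of $\alpha$ on $(r_j\oplus r')\circ\varphi_{\tau\otimes\delta_P^{-1/2}}$. Accordingly $z_M=z_1z_2$. By (F2), $z_2$ lies in $\mathfrak{Z}(M)$, since $\delta_P^{1/2}$ takes values in $R^\times$. On the Lie algebra of $U_L$, the cocharacter $\mu$ of $G_j$ has weight $-1$ with multiplicity $d_n-d_j$ and no other nonzero weight. So $\delta_P^{-1/2}=|\simi|^{(d_n-d_j)/2}$ on $G_j$. By Lemma \ref{twist}(a), $z_1$ is an Euler operator of $G_j$.

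The function $z_2\Phi_M$ is $R$-valued, smooth and left $B$-invariant, and it satisfies (\ref{equivariance}). Restrict it to $G_j$ and multiply by $|\simi|^{-a}$. This gives a $B$-invariant function $\psi$ on $Y_j=G_j/H_j$ that is fixed by an open subgroup. By Lemma \ref{twist}(a),
\[
\Rad_L\bigl((z\Phi)(-,v)\bigr)(y)=(z_1z_2\Phi_M)(1)=(z_1^{(-a)}\psi)(1),
\]
and $z_1^{(-a)}$ is again an Euler operator. The right side lies in $\#B\cdot R$ by $\mathrm{P}(j)$.
\end{proof}

Together with Proposition \ref{unfold}, this gives the following.

\begin{corollary}\label{nonzero}
If $\mathrm{P}(j)$ holds for all $j<n$, then Theorem \ref{divisibility} holds for $G_n$ whenever $v\neq0$. \qed
\end{corollary}

\subsection{The zero vector}

\begin{lemma}\label{base}
For $1\leq n\leq3$ there is $s_0\in\frac{d_n}2+\ZZ$ such that $\Eu_{s_0}$ annihilates $\Sc(Y_n)$. In particular, $\mathrm{P}(n,s_0)$ holds.
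\end{lemma}

\begin{proof}
Apply Theorem \ref{eulerclass} to $H_n\subset G_n$, with $V=0$ and $A=1$. Here $Z_0=\Fl_H=(\mathbb{P}^1)^n$, inside the Lagrangian Grassmannian. The tangent bundle of the latter is the symmetric square of the dual tautological bundle. So $\eu(N)=\prod_{i<j}(t_i+t_j)$, where the $t_i$ are the hyperplane classes. For $n=1,2,3$ this equals
\[
1,\qquad t_1+t_2,\qquad2t_1t_2t_3.
\]
Hence $2(z\psi)(1)\in p^mR$ for all $m$, all $z\in\Eu_{s_0}$ and all $\psi$. So $(z\psi)(1)=0$. Applying this to the translates of $\psi$ gives $z\psi=0$.
\end{proof}

\begin{lemma}\label{shift}
Let $1\leq n\leq3$, and assume $\mathrm{P}(j)$ for all $j<n$. Then $\mathrm{P}(n,s)$ implies $\mathrm{P}(n,s-1)$.
\end{lemma}

\begin{proof}
Give each nondegenerate plane in $W$ the Haar measure for which self-dual lattices have volume $1$. Write $W_1(y)$ for the first plane of $y$. The formula
\[
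(J\Phi)(y)=\int_{W_1(y)}\Phi(y,v)\,dv
\]
defines a $G_n$-map $\Sc(Y_n\times W)\to\Sc(Y_n)\otimes|\simi|$. So $J(z\Phi)=z^{(1)}J\Phi$ for $z\in\Eu_s$. By Lemma \ref{twist}(a), every element of $\Eu_{s-1}$ is of the form $z^{(1)}$.

Let $A$ fix $y_0$, and let $\psi\in\Sc(Y_n)^A$. Choose an $A$-stable lattice $\Omega\subset W$, and put
\[
\Phi(y,v)=\mathrm{vol}\bigl(\Omega\cap W_1(y)\bigr)^{-1}\,\psi(y)\,\ch(\Omega)(v).
\]
The volume is a power of $q$ and is locally constant in $y$. So $\Phi\in\Sc(Y_n\times W)^A$ and $J\Phi=\psi$. For $v\in W_1(y_0)$, we have $(z\Phi)(y_0,v)\in\#A_v\cdot R$. This follows from Corollary \ref{nonzero} if $v\neq0$, and from $\mathrm{P}(n,s)$, applied to $\Phi(-,0)$, if $v=0$. By Corollary \ref{integral},
\[
(z^{(1)}\psi)(y_0)=J(z\Phi)(y_0)\in\#A\cdot R.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{divisibility}]
We prove $\mathrm{P}(n)$ by induction. For $n=0$, the space $\Sc(Y_0)$ is the trivial representation. An element $\mathfrak{D}_\alpha\in\Eu_s$ acts on it by $\epsilon^0(\alpha)$, which is congruent to $\epsilon^s(\alpha)=0$ modulo $q-1$. The order of a finite $p$-subgroup of $F^\times$ divides $q-1$, so $\mathrm{P}(0)$ holds.

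Let $1\leq n\leq3$, and assume $\mathrm{P}(j)$ for $j<n$. Lemmas \ref{base} and \ref{shift} give $\mathrm{P}(n,s)$ for all $s\leq s_0$. The centre of $G_n$ acts trivially on $Y_n$, so Lemma \ref{twist}(b) gives $\mathrm{P}(n,s)$ for all $s\geq-s_0$. A second application of Lemma \ref{shift} gives it for all $s$. This proves $\mathrm{P}(n)$.

The theorem now follows from Corollary \ref{nonzero} when $v\neq0$, and from $\mathrm{P}(n)$, applied to $\Phi(-,0)$, when $v=0$.
\end{proof}

\begin{thebibliography}{BZSV24}

\bibitem[BZSV24]{BZSV} D. Ben-Zvi, Y. Sakellaridis and A. Venkatesh, \emph{Relative Langlands duality}, arXiv:2409.04677.

\bibitem[Ber84]{Ber} J. Bernstein, \emph{Le ``centre'' de Bernstein} (r\'edig\'e par P. Deligne), Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984, 1--32.

\bibitem[BDK86]{BDK} J. Bernstein, P. Deligne and D. Kazhdan, \emph{Trace Paley--Wiener theorem for reductive $p$-adic groups}, J. Analyse Math. \textbf{47} (1986), 180--192.

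\bibitem[CFL24]{CFL} L. Cai, Y. Fan and S. Lai, \emph{Euler systems and relative Satake isomorphism}, arXiv:2410.18392.

\bibitem[CRJ20]{CRJ} A. Cauchi and J. Rodrigues Jacinto, \emph{Norm-compatible systems of Galois cohomology classes for $\mathrm{GSp}_6$}, Doc. Math. \textbf{25} (2020), 911--954.

\bibitem[EG98]{EG} D. Edidin and W. Graham, \emph{Localization in equivariant intersection theory and the Bott residue formula}, Amer. J. Math. \textbf{120} (1998), 619--636.

\bibitem[FS21]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GG09]{GG} W. T. Gan and N. Gurevich, \emph{CAP representations of $G_2$ and the spin $L$-function of $\mathrm{PGSp}_6$}, Israel J. Math. \textbf{170} (2009), 1--52.

\bibitem[GS23]{GS} A. Graham and S. W. A. Shah, \emph{Anticyclotomic Euler systems for unitary groups}, Proc. Lond. Math. Soc. (3) \textbf{127} (2023), 1577--1680.

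\bibitem[Gro24]{Gr1} A. Groutides, \emph{On Rankin--Selberg integral structures and Euler systems for $\mathrm{GL}_2\times\mathrm{GL}_2$}, arXiv:2407.01377.

\bibitem[Gro26]{Gr2} A. Groutides, \emph{Explicit denominator bounds for primitive Beilinson--Flach Euler systems}, arXiv:2612.05691.

\bibitem[Hub96]{Hub} R. Huber, \emph{\'Etale cohomology of rigid analytic varieties and adic spaces}, Aspects of Mathematics E30, Vieweg, 1996.

\bibitem[Kat04]{Kato} K. Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004), 117--290.

\bibitem[Kos21]{Kos} T. Koshikawa, \emph{Eichler--Shimura relations for local Shimura varieties}, arXiv:2106.10603.

\bibitem[Laf18]{Laf} V. Lafforgue, \emph{Chtoucas pour les groupes r\'eductifs et param\'etrisation de Langlands globale}, J. Amer. Math. Soc. \textbf{31} (2018), 719--891.

\bibitem[LZ18]{LZ} V. Lafforgue and X. Zhu, \emph{D\'ecomposition au-dessus des param\`etres de Langlands elliptiques}, arXiv:1811.07976.

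\bibitem[LW25]{LW} S. Liu and Z. Wang, \emph{Higher period integrals and derivatives of $L$-functions}, arXiv:2504.00275.

\bibitem[LSZ22]{LSZ} D. Loeffler, C. Skinner and S. L. Zerbes, \emph{Euler systems for $\mathrm{GSp}(4)$}, J. Eur. Math. Soc. \textbf{24} (2022), 669--733.

\bibitem[PS18]{PS} A. Pollack and S. Shah, \emph{The spin $L$-function on $\mathrm{GSp}_6$ via a non-unique model}, Amer. J. Math. \textbf{140} (2018), 753--788.

\bibitem[Sch17]{Sch} P. Scholze, \emph{\'Etale cohomology of diamonds}, arXiv:1709.07343.

\bibitem[SW20]{SW} P. Scholze and J. Weinstein, \emph{Berkeley lectures on $p$-adic geometry}, Ann. of Math. Stud. 207, Princeton University Press, 2020.

\bibitem[Sha24a]{Sh1} S. W. A. Shah, \emph{Horizontal norm compatibility of cohomology classes for $\mathrm{GSp}_6$}, arXiv:2409.03738.

\bibitem[Sha24b]{Sh2} S. W. A. Shah, \emph{On constructing zeta elements for Shimura varieties}, arXiv:2409.03517.

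\bibitem[Wan25]{Wang} Z. Wang, \emph{Special cycle on shtukas and categorical trace}, arXiv:2509.05526.

\end{thebibliography}

\end{document}
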